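\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\PP{\mathbb{P}}
\newcommand\Pone{{\PP^1}}
\newcommand\Ptwo{{\PP^2}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\Ga{\mathbb{G}_\mathrm{a}}
\newcommand\Gm{\mathbb{G}_\mathrm{m}}
\newcommand\one{\mathbf{1}}
\newcommand\cD{\mathcal{D}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}
\newcommand\fS{\mathfrak{S}}
\newcommand\eps{\varepsilon}
\newcommand{\Aone}{{\mathbf A}_1}
\newcommand{\Atwo}{{\mathbf A}_2}
\newcommand{\Athree}{{\mathbf A}_3}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\newtheorem*{theorem*}{Theorem}
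\newtheorem{lemma}{Lemma}

\begin{document}

\title[Manin's conjecture without a group action]{Manin's conjecture for
surfaces of arbitrary Picard rank without a group action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, for every split rational
surface over $\QQ$ whose anticanonical class is the sum of an effective class
and the classes of two conic bundles with reduced fibres. This covers families
of arbitrarily large Picard rank that have no vector fields, such as the
blow-ups of $\Pone\times\Pone$ in any number $\ell\ge3$ of rational points on the
diagonal.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth projective surface over $\QQ$ that is \emph{split
rational}, i.e., obtained from $\Ptwo$ or a Hirzebruch surface by successive
blow-ups of rational points. Suppose that $-K_S$ is big, and let $H$ be the
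height attached to an adelic metric on the anticanonical bundle. Some curves
may contain more points of small height than the rest of $S$. One therefore
passes to a dense open subset $U$ and studies
\[N_U(B)=\#\{x\in U(\QQ)\mid H(x)\le B\}.\]
The formula proposed by Manin \cite{FMT} and Peyre \cite{Peyre} is
\begin{equation}\label{eq:manin}
  N_U(B)\sim\alpha(S)\,\tau(S)\,B(\log B)^{\rho-1},
\end{equation}
where $\rho$ is the rank of $\Pic(S)$; the constants are recalled in
Section~\ref{sec:prelim}.

For surfaces, the known cases of \eqref{eq:manin} have two main sources.
\begin{itemize}
\item If $S$ is an \emph{equivariant compactification} of an algebraic group,
  one works on the adelic points of the group. This settles tori \cite{BT},
  vector groups \cite{CLT} and, for normal crossings boundary, all connected
  solvable groups \cite{TBTT}. There is no restriction on $\rho$, but the
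  hypothesis is rarely met. Derenthal and Loughran \cite{DL} listed the del
  Pezzo surfaces that compactify $\Ga^2$, and found a quartic one that
  compactifies $\Ga\rtimes\Gm$.
\item Other surfaces have been treated one at a time, or in small families, by
  means of \emph{universal torsors} or \emph{conic bundles}. Examples are smooth
  quintic del Pezzo surfaces \cite{Bre,HBL}, a smooth quartic one \cite{BB},
  and a number of singular ones \cite{Der,LeB}. See \cite[Section~1.1]{CDH} for
  a recent account.
\end{itemize}

In large Picard rank, all proofs of \eqref{eq:manin} that we know in the
literature need a group action. Without one, Frei, Loughran and Sofos
\cite{FLS} obtained lower bounds of the expected order for certain conic
bundles, and Frei and Loughran \cite{FL} obtained asymptotic formulas for some
heights that are not anticanonical. Bigness of the anticanonical class does not
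by itself guarantee Manin's conjecture, as a threefold found by Lehmann and
Tanimoto shows \cite{LT}.

Our aim is to replace the group action by a condition in $\Pic(S)$. We call a
conic bundle $S\to\Pone$ \emph{reduced} if all its fibres are reduced. A
fibre may have any number of components.

\begin{theorem*}
  Let $S$ be a split rational surface over $\QQ$. Let $C,C'$ be the fibre
  classes of two reduced conic bundles on $S$, not necessarily distinct, and
  suppose that $-K_S-C-C'$ is effective or zero. Then $-K_S$ is big, and there
  is a dense open subset $U\subset S$ such that \eqref{eq:manin} holds for every
  adelic metric on the anticanonical bundle. In particular, this applies to
  \begin{itemize}
  \item the blow-up of $\Pone\times\Pone$ in any number of rational points on
    the diagonal, which may be infinitely near along the diagonal,
  \item the blow-up of $\Ptwo$ in any non-empty finite set of rational points,
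    all but at most two of which are collinear,
  \item every smooth split del Pezzo surface of degree $4$.
  \end{itemize}
\end{theorem*}

For $\ell\ge3$ distinct points, the surfaces in the first item have Picard rank
$\ell+2$, depend on $\ell-3$ moduli and have no non-zero vector fields. When all
the points collide, they become compactifications of $\Ga\rtimes\Gm$; for
$\ell=4$ this gives the singularity type of the example in \cite{DL}.
Table~\ref{tab:overview} shows where earlier results lie within this family.

\begin{table}[ht]
  \centering
  \begin{tabular}{|c|c||c|c||c|}
    \hline
    $\ell$ & multiplicities & type & $\Aut^0$ & earlier work\\
    \hline\hline
    4 & $4$ & $\Athree+\Aone$ & $\Ga\rtimes\Gm$ & \cite{Der}\\
    & $3,1$ & $\Atwo+\Aone$ & $\Gm$ & \cite{LeB}\\
    & $2,2$ & $3\Aone$ & $\Gm$ & \cite{LeB}\\
    & $2,1,1$ & $2\Aone$ (9 lines) & trivial & --\\
    & $1,1,1,1$ & $\Aone$ & trivial & --\\
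    \hline
    $\ge5$ & one point & $-K_S$ not nef & $\Ga\rtimes\Gm$ & \cite{TBTT}\\
    & two points & $-K_S$ not nef & $\Gm$ & --\\
    & three or more & $-K_S$ not nef & trivial & --\\
    \hline
  \end{tabular}
  \smallskip
  \caption{Blow-ups of $\Pone\times\Pone$ in $\ell$ points of the diagonal.}
  \label{tab:overview}
\end{table}

The theorem gives no rate of convergence, and it does not reach del Pezzo
surfaces of degree at most $3$: if $-K_S$ is nef, the hypothesis forces
$K_S^2\ge4$.

In Section~\ref{sec:prelim}, we count points on a single fibre.
Section~\ref{sec:strategy} explains how the two conic bundles share the points
between them, following de la Bret\`eche and Browning \cite{BB}. Summing over the
fibres leads to divisor sums along arbitrarily many linear forms, which we
evaluate by an elementary method in Section~\ref{sec:divisors}. The general
statement is proved in Section~\ref{sec:proof}, and the examples are discussed in
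Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

We keep the hypotheses of the theorem. Let $\pi,\pi'$ be the two conic bundles,
with $\pi'=\pi$ if $C=C'$, and let $D\ge0$ be a divisor over $\QQ$ of class
$-K_S-C-C'$. Implied constants may depend on $S$, on the metric, on the choices
made in this section and on an arbitrarily small $\eps>0$.

If $C\ne C'$, then $C+C'$ is big. If $C=C'$, then $C\cdot D=2$, so $C+\eps D$ is
big. In both cases $-K_S$ is big. Hence the Cox ring of $S$ is finitely
generated \cite{TVV}, and the effective cone is generated by finitely many
curves. The set
\[\cN=\{\beta\in\Pic(S)^\vee_\RR\mid \beta\ge0\text{ on effective classes},\
\beta(-K_S)=1\}\]
is a compact polytope. On the hyperplane $\beta(-K_S)=1$, let $\vol$ be the
quotient of the lattice measure $d\beta$ by $d\beta(-K_S)$. The metric defines
measures $\tau_v$ on $S(\QQ_v)$, and Peyre's constants are
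\[\alpha(S)=\vol(\cN),\qquad
\tau(S)=\tau_\infty(S(\RR))\prod_p(1-1/p)^\rho\,\tau_p(S(\QQ_p)).\]

\medskip

Since $S$ is split, every singular fibre of $\pi$ lies over a rational point and
is a tree of projective lines defined over $\QQ$. As it is reduced, a component
$F$ has exactly $-F^2$ neighbours. The leaves are therefore $(-1)$-curves, and
the fibre can be contracted onto any of its subtrees. Contracting every fibre
onto one component gives the projectivisation of a vector bundle on $\Pone$.

Choose $n\ge3$ \emph{special} points of $\Pone(\QQ)$, including $0$, $\infty$
and all points with singular fibre. They are the zeros of primitive integral
linear forms $L_1,\dots,L_n$. Let $F_{i0},\dots,F_{ir_i}$ be the components of
the fibre over $L_i=0$, and put $r=\sum r_i=\rho-2$. We write $\dist$ for the
distance in the dual tree of a fibre. Make the same choices for $\pi'$.

Let $U$ be the complement of $D$, of the special fibres of $\pi$ and $\pi'$, and
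of finitely many curves generating the effective cone.

Fix a finite set $\Sigma$ of places, containing $\infty$, outside which the
following hold. The surface $S$ and the map $\pi$ have a model that is smooth
and projective over the ring of $\Sigma$-integers and induces the metric; the
special points stay distinct; the configuration of the fibres does not change;
and each section of $\pi$ contained in $S\setminus U$ extends to a section of
the model.

We represent $t\in\Pone(\QQ)$ by coprime integers and put
$|t|=\max\{|t_0|,|t_1|\}$. For $x\in S(\QQ)$, let
\[T(x)=|\pi(x)|,\qquad T'(x)=|\pi'(x)|,\qquad R(x)=H(x)/T(x)^2.\]
Thus $R$ is the height of an adelic metric $\|\cdot\|$ on
$\omega_\pi^{-1}=\omega_S^{-1}\otimes\pi^*\omega_\Pone$. On a non-special fibre
$S_t\cong\Pone$, this is a metric on the tangent bundle. It defines measures
$\tau_{t,v}$, whose integral against the Tamagawa measure of the base is
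$\tau_v$.

A metric on the tangent bundle of a projective line over $\QQ_v$ is called
\emph{standard} if, in some coordinate $z$, the norm of $\partial_z$ is
$\max\{1,|z|_v\}^{-2}$ for finite $v$, or $(1+z^2)^{-1}$ for $v=\infty$. An
adelic metric that is standard at every place corresponds to a lattice in
$\RR^2$ of covolume $1$. Rational points are then pairs $\pm\mathbf v$ of
primitive vectors, and the height is the squared length of $\mathbf v$.

\medskip

Let $t$ be non-special and $p\notin\Sigma$. The \emph{type} of a point of
$S_t(\QQ_p)$ is the vector $\nu=(\nu_{ij})$ of its intersection multiplicities
with the closures of the $F_{ij}$ in the model. It satisfies
$\sum_j\nu_{ij}=v_p(L_i(t))$, so at most one $i$ occurs. We call a vector of
non-negative integers with these sums \emph{admissible} if it is zero, or has
support one component $F$, or has support two adjacent components. In these
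three cases, put $k(\nu)=0$, $-F^2$, $2$, respectively, and
\[w_p(\nu)=1-\frac{k(\nu)}{p+1}.\]
For all other $\nu$, put $w_p(\nu)=0$.

\begin{lemma}\label{lem:good}
  Only admissible types occur. For admissible $\nu$, there is a standard metric
  $\|\cdot\|'$ on $S_t$ over $\QQ_p$ with the following properties.
  \begin{itemize}
  \item The points of type $\nu$ form the complement of $k(\nu)$ of the $p+1$
    residue classes.
  \item At each point $x$, we have $\|\cdot\|=p^{c(x)}\|\cdot\|'$ with
    $c(x)\ge0$, and $c(x)=0$ if $x$ has type $\nu$.
  \item If the type of $x$ has support one component $F$ of the $i$-th special
    fibre, then $c(x)=\sum_j\nu_{ij}\dist(F,F_{ij})$.
  \end{itemize}
\end{lemma}

\begin{proof}
  This is clear if $p$ divides no $L_i(t)$. Otherwise, let $m=v_p(L_i(t))>0$ and
  pull back the model along $t$ to $\ZZ_p$. At each node of its closed fibre,
  the resulting scheme has an equation $z_1z_2=p^m$, up to a unit. Its minimal
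  resolution is crepant. It has a reduced closed fibre, whose dual tree arises
  by replacing each edge with a path of length $m$. Each $\QQ_p$-point reduces to
  a smooth point of this fibre, and the components correspond to the admissible
  types.

  Contract the closed fibre onto the component of type $\nu$, which has $k(\nu)$
  neighbours. We obtain $\PP^1_{\ZZ_p}$, and let $\|\cdot\|'$ be its metric. Each
  step undoes the blow-up of a smooth point of a reduced fibre. Hence the
  discrepancy of any component equals its distance from the remaining one, and
  $c(x)$ is this distance for the component that $x$ meets. All three assertions
  follow.
\end{proof}

For $v\in\Sigma$, put
\[W_v(t)=1+\max_i\log^+\frac{\max\{|t_0|_v,|t_1|_v\}}{|L_i(t)|_v},\qquad
W(t)=\prod_{v\in\Sigma}W_v(t).\]

\begin{lemma}\label{lem:bad}
  For $v\in\Sigma$, the set $S_t(\QQ_v)$ is covered by $O(W_v(t))$ subsets, on
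  each of which $\|\cdot\|$ is within a bounded factor of a standard metric.
\end{lemma}

\begin{proof}
  By compactness, it is enough to work near a point $x_0\in S(\QQ_v)$. If $\pi$
  is smooth at $x_0$, then a contraction to a $\Pone$-bundle is an isomorphism
  near $x_0$. In a fibre coordinate $z$ vanishing at $x_0$, we have
  $\|\partial_z\|\asymp1$, so one standard metric suffices.

  If $x_0$ is a node of its fibre, then $S$ is isomorphic near $x_0$ to the
  blow-up of a $\Pone$-bundle in a point $z=\varpi=0$, where $\varpi$ is a local
  parameter on the base. Here $z$ and $\varpi/z$ are local coordinates, and
  $z\partial_z$ generates $\omega_\pi^{-1}$. The range
  $|\varpi|_v\ll|z|_v\ll1$ is covered by $O(W_v(t))$ annuli $|z|_v\asymp|a|_v$.
  On each, we use the standard metric of the coordinate $z/a$.
\end{proof}

By a \emph{pair} $(t,e)$, we mean a non-special $t\in\Pone(\QQ)$ together with
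positive integers $e_{ij}$ such that $\prod_je_{ij}$ is the part of $|L_i(t)|$
prime to $\Sigma$, for each $i$. Let $N(t,e;X)$ be the number of
$x\in S_t(\QQ)$ with $R(x)\le X$ that have type $v_p(e)$ at every
$p\notin\Sigma$. With $\sigma_\infty=1$ and $\sigma_p=1-1/p$, put
\[\tau(t,e)=\prod_{v\in\Sigma}\sigma_v\tau_{t,v}(S_t(\QQ_v))
\prod_{p\notin\Sigma}(1-p^{-2})\,w_p(v_p(e)).\]
By Lemma~\ref{lem:bad}, $\tau(t,e)\ll W(t)$. If $\tau(t,e)=0$, then
$N(t,e;X)=0$.

Otherwise, we attach a lattice $\Lambda(t,e)$ to the pair. At $p\notin\Sigma$,
take the standard metric of Lemma~\ref{lem:good}. At $v\in\Sigma$, take the one
given by a fixed trivialisation of $\pi$ over the complement of the special
points. Let $\lambda(t,e)\ll1$ be the length of a shortest non-zero vector of
$\Lambda(t,e)$.

\begin{lemma}\label{lem:fibre}
  \begin{enumerate}
  \item We have $N(t,e;X)\ll W(t)(1+X)$.
  \item Fix $M,\gamma>0$. As $B\to\infty$, we have
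    \[N(t,e;X)=\left(\tfrac12+o(1)\right)\tau(t,e)X,\]
    uniformly for $\tau(t,e)\ne0$, $W(t)\le M$, $|t|\le B$, $X\le B$ and
    $\lambda(t,e)^2X\ge B^\gamma$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  A plane lattice of covolume $1$ has $O(1+X)$ primitive vectors of squared
  length at most $X$. So (1) follows from Lemmas~\ref{lem:good}
  and~\ref{lem:bad}.

  For (2), write $\Lambda,\lambda$ for the lattice and its minimum, and
  $w=\prod_{p\notin\Sigma}w_p(v_p(e))$. Note that $w\gg B^{-\eps}$. On points of
  the given type, $R$ is the squared length multiplied by
  $\prod_{v\in\Sigma}f_{t,v}$, where $f_{t,v}$ is the standard metric divided by
  $\|\cdot\|$. As $W(t)\le M$, the $f_{t,v}$ lie in a compact set of positive
  continuous functions on $\Pone(\QQ_v)$. We approximate them uniformly by
  functions that are constant on sectors, respectively on classes in
  $\Pone(\ZZ/q\ZZ)$ for a fixed $q$ composed of primes in $\Sigma$.

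  We must then count primitive vectors in a sector of radius $\asymp\sqrt X$
  that lie in a given class modulo $q$ and avoid the classes excluded by
  Lemma~\ref{lem:good}. The conditions at the primes dividing
  $q\prod e_{ij}$, including primitivity, are expressed by a signed sum of
  $O(B^\eps)$ indicator functions of sublattices of $\Lambda$. Primitivity at the
  other primes is detected by M\"obius inversion over $m\ll\sqrt X/\lambda$.
  For each $m$, the lattices involved have minimum at least $m\lambda$. So their
  numbers of non-zero points are given by area over covolume, with error
  $O(\sqrt X/(m\lambda))$. The total error, including that of completing the sum
  over $m$, is
  \[O(B^\eps\sqrt X/\lambda)=O(XB^{\eps-\gamma/2})=o(wX).\]
  Refining the approximations, we find that $N(t,e;X)$ is asymptotic to
  $(3/\pi)wX$ times the product of the mean values of the $f_{t,v}^{-1}$. This is
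  $\tau(t,e)X/2$, since a standard metric gives $\Pone(\RR)$ the measure $\pi$
  and $\Pone(\QQ_p)$ the measure $1+1/p$.
\end{proof}

\section{Strategy}\label{sec:strategy}

A height attached to $D$ is bounded below on $U(\QQ)$. Hence
\begin{equation}\label{eq:hyperbola}
  T(x)T'(x)\ll H(x)\qquad(x\in U(\QQ)).
\end{equation}
Every point of height at most $B$ thus lies on a fibre of $\pi$ or of $\pi'$ over
a point of height $O(\sqrt B)$, and we count it there. For quartic del Pezzo
surfaces, where $D=0$, this use of two conic bundles is the starting point of
\cite{BB} and \cite{BS}.

Let $\cP=\{\beta\in\cN\mid\beta(C)\le\beta(C')\}$. We will show that
\begin{equation}\label{eq:half}
  \begin{split}
    &\#\{x\in U(\QQ)\mid H(x)\le B,\ T(x)\le T'(x)\}\\
    &\qquad=(\vol(\cP)\tau(S)+o(1))B(\log B)^{\rho-1},
  \end{split}
\end{equation}
and that for $C\ne C'$ the same holds with $T(x)<T'(x)$. If $C=C'$, this is
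\eqref{eq:manin}. Otherwise, we add the formulas for $\pi$ and $\pi'$.

The classes $-K_S$, $C$ and $F_{ij}$ with $j\ge1$ are a basis of a subgroup of
index $2$ in $\Pic(S)$, as one sees by contracting these $F_{ij}$. Therefore
\[y_0=\beta(C),\qquad y_{ij}=\beta(F_{ij})\quad(j\ge1)\]
are coordinates on the hyperplane $\beta(-K_S)=1$, and $\vol=\frac12dy$. To a pair
$(t,e)$ we attach the point $\beta_{t,e}$ of this hyperplane with
\[y_0=\frac{\log|t|}{\log B},\qquad y_{ij}=\frac{\log e_{ij}}{\log B}.\]
The pairs relevant to \eqref{eq:half} will be essentially those with
$\beta_{t,e}\in\cP$. To sum Lemma~\ref{lem:fibre} over them, we need two things.
\begin{itemize}
\item \emph{The distribution of the pairs.} Correlations of divisor functions
  along many linear forms were evaluated by Matthiesen \cite{Mat}, and for higher
  divisor functions in \cite{MSTT}, using the inverse theorem for the Gowers
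  norms. We must also prescribe the size of each divisor. We will show that a
  prime factor can be moved from a divisor to its cofactor at a negligible cost.
  After boundedly many such moves, all divisors are so small that lattice point
  counting applies. Inserting an average over prime factors is a familiar device,
  going back to the Tur\'an--Kubilius inequality.
\item \emph{The shape of the lattices.} A very short vector of $\Lambda(t,e)$ is a
  point of unusually small height on $S$. If it lies in $U$, then
  \eqref{eq:hyperbola} shows that such $t$ are rare. If it lies on a section
  contained in $S\setminus U$, then $\beta_{t,e}$ cannot be well inside $\cN$.
\end{itemize}

\section{Divisor sums}\label{sec:divisors}

In this section, $T\ge2$ is a parameter and $t$ ranges over $\ZZ^2$. Recall that
the $L_i$ are primitive and pairwise non-proportional, and that $\pm t_0,\pm t_1$
are among them. We write $\EE_p$ for the average over the primes in $[P,2P)$.

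\begin{lemma}\label{lem:primes}
  Let $b$ be a non-zero integer and $P\ge2$, and suppose that
  $N=T/|b|\gg P^{2^{n+1}}$. Let $J_p$ be intervals, possibly empty, whose
  elements are $O(N)$, and put
  \[g(y)=\EE_p\,(p\one_{p\mid y}-1)\one_{J_p}(y).\]
  Let $f_2,\dots,f_n$ be functions on $\ZZ$, bounded by $1$ and supported on
  integers of size $O(T)$. Then
  \[\sum_{t:\ b\mid L_1(t)}g(L_1(t)/b)\prod_{i\ge2}f_i(L_i(t))
  \ll\frac{T^2}{|b|}P^{-2^{-n}}.\]
\end{lemma}

\begin{proof}
  Put $k=n-1$ and define $G\ge0$ by
  \[G^{2^k}=N^{-k-1}\sum_{y\in\ZZ,\,h\in\ZZ^k}\
  \prod_{\omega\in\{0,1\}^k}g(y+\omega\cdot h).\]
  Choose coordinates $(x,u)$ on $\ZZ^2$ with $x=L_1$. Write $x=by$ and
  $u=u_0+bu'$ with $0\le u_0<|b|$. For fixed $u_0$, the factor $f_i(L_i(t))$ is
  a bounded function of $L_i(y,u')$, and $y,u'\ll N$.

  We use the generalised von Neumann inequality \cite[Lemma~11.4]{TV}. It
  states that, modulo a prime, the average of a product of functions of $n$
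  pairwise independent binary linear forms is at most the $U^{n-1}$-norm of any
  one of them, if the others are bounded by $1$. Working modulo a sufficiently
  large prime of size $\asymp N$, we see that each $u_0$ contributes $O(N^2G)$.
  As $|b|N^2=T^2/|b|$, it remains to show that $G^{2^k}\ll P^{-1/2}$.

  Expand $G^{2^k}$ as an average over tuples of primes $(p_\omega)$. For each
  tuple, we sum a function of $(y,h)$ whose size and period are $O(P^{2^k})$ over
  a convex set of diameter $O(N)$. Replacing the function by its mean changes
  $G^{2^k}$ by $O(P^{2^{k+1}}/N)=O(1/P)$. By the Chinese remainder theorem, the
  mean is a product over the distinct primes in the tuple. A prime occurring once
  gives the factor $0$. A prime $p$ occurring $s\ge2$ times gives $O(p^{s-2})$,
  because any two of the forms $y+\omega\cdot h$ are independent modulo $p$. There
  are $\asymp P/\log P$ primes in $[P,2P)$, so the tuples with $m$ distinct primes
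  contribute
  \[\ll(P/\log P)^{m-2^k}P^{2^k-2m}\ll P^{-1/2}.\qedhere\]
\end{proof}

A \emph{cell} is a subset $\Omega\subset[-T,T]^2$ defined by conditions
$L_i(t)\in I_i$, where the $I_i$ are intervals not containing $0$. We may assume
that their elements are $O(T)$. Let $A$ be a coset of a subgroup of index $q$ in
$\ZZ^2$. For a vector $d=(d_{ij})_{j\ge1}$ of $r$ positive integers, let $\xi(d)$
be the density in $\ZZ^2$ of
\[A(d)=\{t\in A\mid d_{i1}\cdots d_{ir_i}\text{ divides }L_i(t)\text{ for all
}i\}.\]
For real $Y_{ij}\ge1$, put
\[\cM(Y)=\sum_{Y_{ij}\le d_{ij}<2Y_{ij}}\#(\Omega\cap A(d)),\qquad
\fS(Y)=\sum_{Y_{ij}\le d_{ij}<2Y_{ij}}\xi(d).\]
We write $|\Omega|$ for the area of $\Omega$.

\begin{lemma}\label{lem:slide}
  For each $\theta>0$, there are $\eta,\delta>0$ with the following property. If
  $\prod_jY_{ij}\ll T^{1-\theta}$ for every $i$, then
  \[\cM(Y)=|\Omega|\,\fS^*+O(T^{2-\delta})\]
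  uniformly in $\Omega$, $A$ and $Y$, where $\fS^*$ is a convex combination of
  values $\fS(Y')$ with $Y'_{ij}\ge\min\{Y_{ij},T^{\eta/2}\}$.
\end{lemma}

\begin{proof}
  Let $\eta=\min\{\theta,1/(2r+1)\}$ and $P=T^{\eta/2^{n+1}}$. We may assume that
  $T$ is large. Suppose that some entry of $Y$ exceeds $T^\eta$, say $Y_{11}$. Let
  $Y^{(p)}$ be the result of dividing this entry by $p$. We claim that
  \begin{equation}\label{eq:slide}
    \cM(Y)=\EE_p\,\cM(Y^{(p)})+O(T^{2+\eps}P^{-2^{-n}}).
  \end{equation}

  We have $\cM(Y)=\sum_{t\in A}\prod_if_i(L_i(t))$, where $f_i(x)\ll T^\eps$
  counts the factorisations $x=d_{i1}\cdots d_{ir_i}u$ with $x\in I_i$, $u\in\ZZ$
  and the $d_{ij}$ in their ranges. The indicator function of $A$ is an average
  of characters of $\ZZ^2$ multiplied by constants of modulus $1$. Each character
  is a function of $L_2(t)$ times a function of $L_3(t)$, both of modulus $1$.
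  Hence Lemma~\ref{lem:primes} remains true with $t$ restricted to $A$.

  Let $\cM'$ be the sum obtained by giving each factorisation counted by $f_1$
  the weight $\EE_p\,p\one_{p\mid d_{11}}$. To estimate $\cM'-\cM(Y)$, fix
  $d_{12},\dots,d_{1r_1},u$, and let $b$ be their product. Apply
  Lemma~\ref{lem:primes} with $y=d_{11}$ and
  $J_p=[Y_{11},2Y_{11})\cap b^{-1}I_1$. This is allowed, since $T/|b|\gg T^\eta$
  whenever $J_p$ is non-empty. Summing over the fixed variables, we see that
  $\cM'-\cM(Y)$ is within the error term of \eqref{eq:slide}.

  In $\cM'$, now substitute $d_{11}=pd'$ and $u'=pu$. Then $\cM'$ is the average
  over $p$ of $\cM(Y^{(p)})$, with each factorisation
  $L_1(t)=d'd_{12}\cdots d_{1r_1}u'$ weighted by $p\one_{p\mid u'}$. To remove this
  weight, fix $d',d_{12},\dots,d_{1r_1}$, whose product $b$ is $O(T^{1-\theta})$.
  Apply Lemma~\ref{lem:primes} with $y=u'$, taking $J_p=b^{-1}I_1$ if
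  $Y_{11}\le pd'<2Y_{11}$ and $J_p=\emptyset$ otherwise. Summing again over the
  fixed variables proves \eqref{eq:slide}.

  Each use of \eqref{eq:slide} divides an entry by at least $P$ and leaves it
  above $T^{\eta/2}$. After a bounded number of steps, we reach vectors $Y'$ with
  all entries at most $T^\eta$. The set $A(d)$ is empty or a coset of a
  sublattice of $\ZZ^2$, so $\#(\Omega\cap A(d))=\xi(d)|\Omega|+O(T)$. Thus
  $\cM(Y')=|\Omega|\fS(Y')+O(T^{1+r\eta})$, and $r\eta<1/2$.
\end{proof}

For $t\in\ZZ_p^2$, let
\[n_p(t)=\prod_i\binom{v_p(L_i(t))+r_i}{r_i}\]
be the number of ways to write each $v_p(L_i(t))$ as an ordered sum of $r_i+1$
non-negative integers. Put $d\mu_p=(1-1/p)^rn_p(t)\,dt$. The next proof shows
that $\mu=\prod_p\mu_p$ is a finite measure on $\widehat\ZZ^2$. Let $\widehat A$
be the closure of $A$ in $\widehat\ZZ^2$.

\begin{lemma}\label{lem:series}
  We have $\fS(Y)\ll q^{-1+\eps}$. For fixed $A$, the sum $\fS(Y)$ tends to
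  $(\log2)^r\mu(\widehat A)$ when all $Y_{ij}$ tend to infinity.
\end{lemma}

\begin{proof}
  We have $\xi(d)=\prod_p\xi_p(v_p(d))$ with $p$-adic densities $\xi_p(\nu)$. We
  extend these by zero to $\nu\in\ZZ^r$, and write $|\nu|$ for the sum of the
  entries. Put
  \[h_p(\nu)=\sum_{\sigma\in\{0,1\}^r}(-1/p)^{|\sigma|}\xi_p(\nu-\sigma),\qquad
  h(a)=\prod_ph_p(v_p(a)).\]
  Then $\xi$ is the convolution of $h$ with $1/\prod d_{ij}$, so
  \[\fS(Y)=\sum_ah(a)\prod_{i,j}\ \sum_{Y_{ij}\le a_{ij}m<2Y_{ij}}\frac1m.\]
  The inner sums are bounded, and tend to $\log2$ for fixed $a$.

  We always have $\xi_p(\nu)\le\min\{p^{-v_p(q)},p^{-|\nu|/n}\}$, whence
  \[\sum_\nu|h_p(\nu)|\ll(1+v_p(q))^rp^{-v_p(q)}.\]
  Suppose that $p\nmid q$ and $p\notin\Sigma$. Then the $L_i$ are pairwise
  independent modulo $p$. So $\xi_p(\nu)=p^{-|\nu|}$ for $|\nu|\le1$, and
  $\xi_p(\nu)\le p^{-2}$ otherwise. It follows that $h_p(\nu)=0$ for $|\nu|=1$,
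  and $\sum_\nu|h_p(\nu)|=1+O(p^{-2})$. Therefore $\sum_a|h(a)|\ll q^{-1+\eps}$.
  Finally, $\sum_\nu h_p(\nu)=(1-1/p)^r\sum_\nu\xi_p(\nu)$ is the $\mu_p$-measure
  of the closure of $A$ in $\ZZ_p^2$. Dominated convergence gives the limit.
\end{proof}

Let $\cT$ be the set of $(t,d)$, where $t\in\ZZ^2$ and $d=(d_{ij})_{j\ge0}$
consists of positive integers with $\prod_jd_{ij}=|L_i(t)|$ for all $i$. Let
$m_T$ be the measure that gives mass $T^{-2}(\log T)^{-r}$ to each
$(t,d)\in\cT$ with $|t|\le T$. Put
\[u(d)=\left(\frac{\log d_{ij}}{\log T}\right)_{j\ge1},\qquad
\cD=\Bigl\{u\in\RR_{\ge0}^r\Bigm|\sum_ju_{ij}\le1\text{ for all }i\Bigr\}.\]

\begin{lemma}\label{lem:equi}
  \begin{enumerate}
  \item There is $\delta>0$ such that, uniformly in $\Omega$ and $A$,
    \[m_T\{t\in\Omega\cap A\}\ll q^{-1+\eps}|\Omega|T^{-2}+T^{-\delta}.\]
  \item As $T\to\infty$, the image of $m_T$ under $(t,d)\mapsto(t/T,t,u(d))$
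    converges weakly on $[-1,1]^2\times\widehat\ZZ^2\times\RR^r$ to the product of
    Lebesgue measure, $\mu$, and Lebesgue measure on $\cD$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (1), we may assume by symmetry that $d_{i0}$ is the largest of the $d_{ij}$,
  for each $i$. The product of the others is then $O(T^{1-1/(r+1)})$. We cover
  them by $O((\log T)^r)$ dyadic boxes and apply Lemmas~\ref{lem:slide}
  and~\ref{lem:series}.

  For (2), fix $A$, a cell $\Omega/T$, and a box of volume $V$ whose closure lies
  in the interior of $\cD$. The $d$ for which $u(d)$ lies in the box are
  approximated from inside and outside by $(V+o(1))(\log T/\log2)^r$ dyadic
  boxes. By the same two lemmas, each contributes
  $(\log2)^r\mu(\widehat A)|\Omega|+o(T^2)$ elements of $\cT$. This identifies the
  limit over the interior of $\cD$.

  Now let $\gamma>0$ be small, and suppose that $u(d)$ lies outside $\cD$ or
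  within $\gamma$ of its boundary. The $t$ with some $|L_i(t)|\le T^{1-\gamma}$
  have mass $o(1)$, by the divisor bound. For the other $t$, some $d_{ij}$ with
  $j\ge0$ is at most $T^{O(\gamma)}$, and it is not the largest factor of
  $|L_i(t)|$. The proof of (1) then needs only $O(\gamma(\log T)^r)$ dyadic boxes
  for large $T$, so the mass is $O(\gamma)$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We first translate Lemma~\ref{lem:equi} into statements about pairs $(t,e)$.

\begin{lemma}\label{lem:base}
  For $B\ge2$, we have
  \begin{equation}\label{eq:W}
    \sum_{(t,e):\ |t|\le B}\frac{W(t)^2}{|t|^2}\ll(\log B)^{\rho-1}.
  \end{equation}
  Let $\cQ$ be a fixed bounded Jordan measurable subset of the hyperplane
  $\beta(-K_S)=1$. Then, with an implied constant independent of $\cQ$,
  \begin{equation}\label{eq:upper}
    \sum_{\beta_{t,e}\in\cQ}\frac1{|t|^2}\ll(\vol(\cQ)+o(1))(\log B)^{\rho-1}.
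  \end{equation}
  If moreover $\cQ\subset\cN$, then
  \begin{equation}\label{eq:main}
    \sum_{\beta_{t,e}\in\cQ}\frac{\tau(t,e)}{|t|^2}
    =(2\vol(\cQ)\tau(S)+o(1))(\log B)^{\rho-1}.
  \end{equation}
\end{lemma}

\begin{proof}
  For $(t,d)\in\cT$ with $t$ primitive, the part $e$ of $d$ prime to $\Sigma$ gives
  a pair. Each pair arises from two vectors $\pm t$ and from
  $\prod_{p\in\Sigma}n_p(t)$ vectors $d$. We work in shells $T/2<|t|\le T$, with
  $T$ a power of $2$.

  For \eqref{eq:W}, choose for each $v\in\Sigma$ an index $i(v)$ that attains the
  maximum in $W_v(t)$. Put $q=\prod_{p\in\Sigma}p^{v_p(L_{i(p)}(t))}$, and let
  $\kappa\le1$ be a power of $2$ with $|L_{i(\infty)}(t)|\asymp\kappa T$. Then $t$
  lies in a lattice of index $q$ and in one of $O(1)$ cells of area
  $O(\kappa T^2)$. Also, $W(t)^2\ll(\log(2q/\kappa))^{O(1)}$. There are
  $(\log T)^{O(1)}$ choices of these data, and $q$ is composed of primes in
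  $\Sigma$. Lemma~\ref{lem:equi}(1) therefore shows that the shell contributes
  $O((\log T)^r)$, which proves \eqref{eq:W}.

  By Lemma~\ref{lem:equi}(1), the part of $\prod_iL_i(t)$ composed of any fixed
  finite set of primes is bounded outside a set of arbitrarily small limiting
  mass. Thus changing $d$ at these primes does not affect the limiting
  distribution of $u(d)$. In particular, we may replace $\beta_{t,e}$ by the point
  with coordinates
  \[y=\frac{\log T}{\log B}\,(1,u(d)).\]
  For a continuous function $\phi$ with compact support, Riemann summation gives
  \begin{equation}\label{eq:riemann}
    \frac{\log2}{(\log B)^{r+1}}\sum_{T}(\log T)^r
    \int_\cD\phi\Bigl(\frac{\log T}{\log B}(1,u)\Bigr)\,du
    \longrightarrow\int\phi\,dy.
  \end{equation}
  The last integral is over the cone on $\{1\}\times\cD$, which contains $\cN$.
  Now \eqref{eq:upper} follows from Lemma~\ref{lem:equi}(2).

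  For \eqref{eq:main}, we give $(t,d)$ the weight
  $\tau_{t,\infty}(S_t(\RR))\prod_p\Psi_p$. Here $\Psi_p=0$ if $p\mid t$, and
  otherwise
  \[\Psi_p=
  \begin{cases}
    \sigma_p\tau_{t,p}(S_t(\QQ_p))/n_p(t),&p\in\Sigma,\\
    (1-p^{-2})\,w_p(v_p(d)),&p\notin\Sigma.
  \end{cases}\]
  We multiply the factors at $v\in\Sigma$ by continuous cut-off functions that
  vanish near the special points. This makes the weight bounded. The cut-offs can
  be removed at the end, by \eqref{eq:W}, the bound $\tau(t,e)\ll W(t)$ and
  monotone convergence; we omit them from the notation.

  For $p\notin\Sigma$, we have $0\le\Psi_p\le1$ and
  \[1-\Psi_p\ll p^{-2}+\one_{p\mid t}
  +\sum_i\bigl(\one_{p^2\mid L_i(t)}+p^{-1}\one_{p\mid L_i(t)}\bigr).\]
  The $m_T$-integral of the right-hand side is $O(p^{-3/2}+T^{-\delta})$ by
  Lemma~\ref{lem:equi}(1), and $O(T^\eps p^{-2})$ by the divisor bound. We use the
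  first estimate for $p\le T^{\delta/2}$ and the second for larger $p$. Dropping
  the factors with $p>z$ then costs $O(z^{-1/2})+o(1)$.

  As $u(d)$ is insensitive to the primes $p\le z$, we may replace each remaining
  $\Psi_p$ by its mean over the $n_p(t)$ possible values of $v_p(d)$. By
  Lemma~\ref{lem:good}, this mean is
  \[\psi_p(t)=\one_{p\nmid t}\,\sigma_p\tau_{t,p}(S_t(\QQ_p))/n_p(t),\]
  which is continuous away from the zeros of the $L_i$. Haar measure on primitive
  vectors maps to $1-1/p$ times the Tamagawa measure of $\Pone(\QQ_p)$. By
  Fubini's theorem,
  \begin{gather*}
    \int\psi_p\,d\mu_p=(1-1/p)^{r+2}\tau_p(S(\QQ_p)),\\
    \frac12\int_{1/2<|t|\le1}\frac{\tau_{t,\infty}(S_t(\RR))}{|t|^2}\,dt
    =(\log2)\,\tau_\infty(S(\RR)).
  \end{gather*}
  We apply Lemma~\ref{lem:equi}(2) and \eqref{eq:riemann}, let $z\to\infty$, and
  approximate the indicator function of $\cQ$ by continuous functions. Since
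  $dy=2\vol$, this gives \eqref{eq:main}.
\end{proof}

If $x\in U(\QQ)$ has $H(x)\le B$ and $T(x)\le T'(x)$, then $t=\pi(x)$ satisfies
$|t|^2\ll B$, by \eqref{eq:hyperbola}. For such $t$, Lemma~\ref{lem:fibre}(1)
gives
\begin{equation}\label{eq:trivial}
  N(t,e;B/|t|^2)\ll W(t)B/|t|^2.
\end{equation}
Using \eqref{eq:W} for both $\pi$ and $\pi'$, we obtain the upper bound
\begin{equation}\label{eq:order}
  N_U(B)\ll B(\log(B+2))^{\rho-1}.
\end{equation}
It holds for all $B>0$, since $H\gg1$ on $U(\QQ)$. We now use it to control the
lattices.

\begin{lemma}\label{lem:shape}
  Fix $M$ and a compact subset $\cQ$ of the interior of $\cP$. There is
  $\gamma>0$ such that the pairs with $\tau(t,e)\ne0$, $W(t)\le M$,
  $\beta_{t,e}\in\cQ$ and
  \begin{equation}\label{eq:skew}
    \lambda(t,e)^2B/|t|^2<B^\gamma
  \end{equation}
  satisfy $\sum|t|^{-2}=o(1)$ as $B\to\infty$.
\end{lemma}

\begin{proof}
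  Each $\beta\in\cQ$ is positive on all non-zero effective classes. It is also
  positive on $-K_S-2C=D+(C'-C)$: either $C\ne C'$ and $\beta(C')>\beta(C)$, or
  $C=C'$ and $D\ne0$. Choose $\gamma$ such that every $\beta\in\cQ$ is at least
  $2\gamma$ on $C$, on $-K_S-2C$ and on each curve in $S\setminus U$. For our
  pairs, this gives
  \begin{equation}\label{eq:range}
    |t|\ge B^{2\gamma},\qquad B/|t|^2\ge B^{2\gamma}.
  \end{equation}

  Let $x_0\in S_t(\QQ)$ correspond to a shortest vector of $\Lambda(t,e)$. Its type
  need not be given by $e$. Nevertheless, Lemma~\ref{lem:good} and
  \eqref{eq:skew} show that
  \[R(x_0)\ll_M\lambda(t,e)^2<B^{-\gamma}.\]
  Consider the pairs with $T/2<|t|\le T$. Each $t$ occurs in $O(T^\eps)$ of them.
  There are three cases.
  \begin{itemize}
  \item \emph{The point $x_0$ lies in $U$.} Then $H(x_0)\ll T^2B^{-\gamma}$. By
    \eqref{eq:order}, this happens for $O(T^{2+\eps}B^{-\gamma})$ values of $t$.
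  \item \emph{It lies on an irreducible curve in $S\setminus U$ that is not a
    section of $\pi$.} Then $t$ lies in a fixed thin subset of $\Pone(\QQ)$. Such a
    set has $O(T^{3/2}\log T)$ points with $|t|\le T$ \cite[Chapter~13]{Serre}.
  \item \emph{It lies on a section $\Gamma\subset S\setminus U$.} We show that this
    is impossible for large $B$. Let $c_{ij}$ be the distance from $F_{ij}$ to the
    component of its fibre that meets $\Gamma$. In $\Pic(S)$, we have
    \[2\Gamma=(-K_S-2C)+(\Gamma^2)C+\sum_{i,j}c_{ij}F_{ij},\]
    because both sides have the same intersection numbers with $\Gamma$ and with
    all $F_{ij}$. As $(-K_S-2C)\cdot\Gamma=\Gamma^2$, we have
    $R(x_0)\asymp|t|^{\Gamma^2}$. The last part of Lemma~\ref{lem:good} gives
    $\lambda(t,e)^2\asymp_MR(x_0)\prod e_{ij}^{c_{ij}}$. Since
    $\prod_je_{ij}\asymp_M|t|$ for each $i$, it follows that
    \[\lambda(t,e)^2B/|t|^2\asymp_MB^{2\beta_{t,e}(\Gamma)}\ge B^{4\gamma},\]
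    contradicting \eqref{eq:skew}.
  \end{itemize}
  We conclude by summing over dyadic $T$ in the range given by \eqref{eq:range}.
\end{proof}

We can now prove \eqref{eq:half}. Write $\mathcal B=B(\log B)^{\rho-1}$ and fix a
large $M$. By \eqref{eq:order}, \eqref{eq:trivial} and \eqref{eq:W}, the points
with $H(x)\le B/M$ or $W(\pi(x))>M$ contribute $O(\mathcal B/M)$.

Let $x\in U(\QQ)$ have $B/M<H(x)\le B$, let $(t,e)$ be the pair recording its
fibre and its types, and suppose that $W(t)\le M$. For a Weil height $H_E$
attached to any fixed class $E$, we have
\begin{equation}\label{eq:heights}
  \log H_E(x)=\beta_{t,e}(E)\log B+O_M(1).
\end{equation}
Indeed, this is clear for $-K_S$ and $C$. It holds for $F_{ij}$ because $x$ stays
away from the special fibres at the places in $\Sigma$, and it follows in general
by linearity. The heights of our generators of the effective cone are bounded
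below on $U(\QQ)$. Hence, if $T(x)\le T'(x)$, then $\beta_{t,e}$ lies within
$o(1)$ of $\cP$.

Choose a compact polytope $\cQ$ in the interior of $\cP$ (empty if the interior is
empty) and a Jordan measurable neighbourhood $\cQ^+$ of $\cP$ with
$\vol(\cQ^+\setminus\cQ)\le M^{-2}$. By \eqref{eq:trivial} and \eqref{eq:upper},
the points with $\beta_{t,e}\notin\cQ$ contribute $O(\mathcal B/M)$ for large $B$.

If $\beta_{t,e}\in\cQ$ and $B$ is large, then \eqref{eq:heights} shows that
$T(x)\le T'(x)$ holds automatically, with strict inequality when $C\ne C'$. By
\eqref{eq:range}, there are $o(B)$ such pairs, and each of their fibres has $O(1)$
points outside $U$. So the remaining points number
\[\sum_{\substack{\beta_{t,e}\in\cQ\\ W(t)\le M}}
\left(N\Bigl(t,e;\frac B{|t|^2}\Bigr)-N\Bigl(t,e;\frac B{M|t|^2}\Bigr)\right)+o(B).\]
The pairs satisfying \eqref{eq:skew} contribute $o(B)$ to this sum and to its
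expected main term, by Lemma~\ref{lem:shape} and \eqref{eq:trivial}. To the others
we apply Lemma~\ref{lem:fibre}(2), with $\gamma/2$ in place of $\gamma$. The
number of points becomes
\[\frac B2\Bigl(1-\frac1M+o(1)\Bigr)
\sum_{\substack{\beta_{t,e}\in\cQ\\ W(t)\le M}}\frac{\tau(t,e)}{|t|^2}+o(B).\]
By \eqref{eq:W}, removing the condition $W(t)\le M$ costs $O(\mathcal B/M)$.
Finally, \eqref{eq:main} shows that the left-hand side of \eqref{eq:half}, with
either form of the inequality when $C\ne C'$, equals
\[\bigl(\vol(\cP)\tau(S)+O(1/M)+o(1)\bigr)\mathcal B.\]
Letting $B$ and then $M$ tend to infinity gives \eqref{eq:half}, and hence
\eqref{eq:manin}.

\section{Deforming a compactification of $\Ga\rtimes\Gm$}\label{sec:examples}

It remains to check the hypothesis for the three classes of surfaces in the
theorem.

\medskip

Let $Z=\sum m_a[a]$ be an effective divisor of degree $\ell$ on $\Pone$, supported
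on rational points. For each $a$, blow up $\Pone\times\Pone$ a total of $m_a$
times, always in the point of the strict transform of the diagonal that lies over
$(a,a)$. Call the result $S_Z$. The diagonal is a section of both projections, so
every centre is a smooth point of its fibre, and both conic bundles stay reduced.
The class $-K_{S_Z}-C-C'$ is that of the strict transform $D$ of the diagonal,
and $D^2=2-\ell$. Thus \eqref{eq:manin} holds for $S_Z$.

Suppose that $\ell\ge3$. Then $\Aut^0(S_Z)$ preserves $D$, so it is the connected
stabiliser of $Z$ in the diagonal $\PGL_2$. This is $\Ga\rtimes\Gm$, $\Gm$ or
trivial according as $Z$ has one, two or more points in its support. In the first
case, the group acts simply transitively on pairs of distinct points of the affine
line, so $S_Z$ is an equivariant compactification of it.

From $-K_{S_Z}=C+C'+D$, one sees that the negative curves are $D$, the exceptional
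curves, and the rulings through the points $(a,a)$. For $\ell=4$, the
$(-2)$-curves are $D$ and a chain of length $m_a-1$ for each $a$. This gives the
quartic del Pezzo surfaces in Table~\ref{tab:overview}.

If $Z$ consists of $\ell\ge3$ distinct points, the constant has a simple form. Let
$y,y',y_1,\dots,y_\ell$ be the values of $\beta$ on $C$, $C'$ and the exceptional
curves. Then $\cN$ is given by
\[0\le y_i\le\min\{y,y'\},\qquad\sum y_i\le y+y',\qquad2y+2y'-\sum y_i=1.\]
On the half where $y\le y'$, substitute $y_i=yu_i$. With $s=u_1+\dots+u_\ell$, we
find
\[\alpha(S_Z)=\frac1{\ell+1}\int_{[0,1]^\ell}\frac{du}{\max\{s,4-s\}^{\ell+1}}.\]
For $\ell=3$, this is the value $1/144$ of the quintic del Pezzo surface. For
$\ell=4$, it is $1/360$.

\medskip

Next, let $S$ be the blow-up of $\Ptwo$ in a non-empty set of distinct rational
points, all but at most two of which lie on a line with strict transform
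$\Gamma$. The lines through any one of the points $a$ form a reduced conic bundle,
with class $C_a$, say. Let $E_a$ be the exceptional curve over $a$. If two points
$a,b$ lie off the line, then $-K_S-C_a-C_b=\Gamma$. If only $a$ lies off it, then
$-K_S-2C_a=\Gamma+E_a$. If all points lie on it, then $-K_S-2C_a=\Gamma+2E_a$ for
any $a$. In the last case $S$ compactifies $\Ga^2$. With two points off the line
and at least three on it, $\Aut^0(S)$ is trivial.

\medskip

Finally, a smooth split quartic del Pezzo surface is the blow-up of $\Ptwo$ in five
rational points in general position. The lines through one of them and the conics
through the other four give reduced conic bundles with $C+C'=-K_S$. This completes
the proof of the theorem.

\end{document}
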